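# The Sullivan conjecture for complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth complete intersections of complex dimension $n\ge 3$ are classified up to diffeomorphism by their total degree, Pontryagin classes and Euler characteristic. In particular, homeomorphic complete intersections of complex dimension at least three are diffeomorphic.

## 1. Introduction

Let $X_n(\mathbf d)\subset\mathbb{CP}^{n+k}$ be a smooth complete intersection of multidegree $\mathbf d=(d_1,\dots,d_k)$ and total degree $d=d_1\cdots d_k$. If $h$ is the hyperplane class, its total Pontryagin class is $(1+h^2)^{n+k+1}\prod_i(1+d_i^2h^2)^{-1}$. Two complete intersections of dimension $n$ *have the same Pontryagin classes* if the coefficients of $h^{2j}$ agree for $2j\le n$.

The Sullivan conjecture [CN, Conjecture 1.2] asserts that, for $n\ge3$, the total degree, Pontryagin classes and Euler characteristic determine the diffeomorphism type. It is the question left open after Theorem A of Kreck's *Surgery and duality* [Kr]. The following cases were known.

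* Kreck and Traving [Kr, §8] proved it when $\operatorname{ord}_p d\ge \frac{2n+1}{2(p-1)}+1$ for all primes $p$ with $p(p-1)\le n+1$.
* The case $n=3$ follows from Wall [Wa] and Jupp [Ju]. Crowley and Nagy [CN] proved the case $n=4$, building on Fang and Klaus [FK]. The recent preprint [LD] treats further low dimensions, with partial results for $n=7$.
* The weaker statement about homeomorphism is known for $5\le n\le7$ [FW], and when $d$ has no prime factor less than $(n+3)/2$ [Fa].

We prove the conjecture in every dimension $n\ge 3$, with no condition on the degrees.

**Theorem A.** *Let $X,X'$ be smooth complete intersections of complex dimension $n\ge3$ with the same total degree and Pontryagin classes. Suppose that $b_n(X)\le b_n(X')$. Then $X'$ is orientation-preservingly diffeomorphic to $X\,\#\,g(S^n\times S^n)$, where $2g=b_n(X')-b_n(X)$.*

**Corollary.** *For smooth complete intersections of complex dimension $n\ge3$, the following are equivalent:*

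1. *they are diffeomorphic;*
2. *they are homeomorphic;*
3. *they have the same total degree, Pontryagin classes and Euler characteristic.*

Indeed, a homeomorphism preserves $h$ up to sign, and it preserves rational Pontryagin classes by Novikov's theorem. So (2) implies (3), and Theorem A shows that (3) implies (1).

**Method.** Kreck's surgery theory reduces the problem to the equality of two twisted stable cohomotopy classes on $\mathbb{CP}^n$. At a prime $p$, these classes are built by repeatedly pulling back along the degree $p$ self-map $\varphi$ of $\mathbb{CP}^\infty$ and multiplying by fibrewise $p$th power maps. We compare them by alternating two principles.

* Agreement modulo Adams filtration about $t$ forces exact agreement on $\mathbb{CP}^{(p-1)t-1}$, by the vanishing line.
* Given that exact agreement, pulling back along $\varphi$ improves the filtration from $t$ to $pt$.

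The two classes lie in differently twisted groups. We compare them using approximate Thom classes, which costs about $2\log_p t$ filtrations. The divisibility of the total degree turns out always to cover this cost.

The Adams filtration of power maps was used by Traving, following Stolz [Kr, §8]. The formulation by degree-$d$ normal invariants and the relevance of the Segal conjecture are due to Crowley and Nagy [CN]. The principle that the $J$-homomorphism has high Adams filtration on highly connected bundles comes from Stolz [St] and Burklund–Hahn–Senger [BHS].

## 2. Reduction to stable cohomotopy

Write $P=\mathbb{CP}^\infty$ and $P^n=\mathbb{CP}^n$, and let $L$ be the hyperplane bundle. A virtual bundle $\xi$ of rank zero determines a local system $S^\xi$ of sphere spectra. For such a system $E$ on $Y$, a spectrum $Z$ and a map $A\to Y$, let $Z^i(Y,A;E)$ be $\pi_{-i}$ of the spectrum of sections of $Z\otimes E$ trivialized over $A$. When $Z$ is the sphere spectrum $\mathbb S$ we write $\pi^i$.

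The fibrewise power map $L\to L^c$ defines a class $u_c\in\pi^0(P;S^{L^c-L})$ of fibre degree $c$. Given two multidegrees, append ones so that both have length $k$, and put

$$E=S^{\sum(L^{d_i}-L)},\qquad \alpha=\prod_i u_{d_i},\qquad \zeta=\sum_i\bigl(L^{d_i}-L^{d_i'}\bigr).$$

Define $E',\alpha'$ in the same way from $\mathbf d'$. Then $E=S^\zeta\otimes E'$.

Put $x=L-1$ and $y=x+\bar x=x^2/(1+x)$. Then $K(P)=\mathbb Z[[x]]$, and complexification identifies $KO(P)$ with $\mathbb Z[[y]]$. Realification becomes $\rho f=f+\bar f$. Let $I=(x)$, so that $I^m$ is the kernel of restriction to $P^{m-1}$. Since $\mathbb Z[[x]]$ is free over $\mathbb Z[[y]]$ on $1$ and $x$,

$$\rho I^{2j-1}=(y^j),\qquad \rho I^{2j}=(2y^j,y^{j+1}),\qquad \ker\rho=(\bar x-x)\mathbb Z[[y]].\tag{1}$$

Equality of Pontryagin classes says that $\sum d_i^{2j}=\sum d_i'^{\,2j}$ for $2j\le n$. Equivalently, $\rho\zeta\in(y^{\lfloor n/2\rfloor+1})$. By (1) there are two cases.

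* *Ordinary case:* $\rho\zeta\in\rho I^{n+1}$. Then $\rho\zeta$ is trivial on $P^n$.
* *Exceptional case:* $n$ is odd and the coefficient of $y^{(n+1)/2}$ in $\rho\zeta$ is odd. Then $\rho\zeta|P^n$ is pulled back from $\pi_{2n}BO$ by the collapse onto the top cell. This group is $\mathbb Z/2$ for $n\equiv1\pmod 4$ and zero for $n\equiv 3\pmod 4$.

Since $[P^n,SO]=0$ [Fu], a trivial oriented stable real bundle on $P^n$ has a unique trivialization up to homotopy. We call the induced trivialization of its system of spheres *linear*.

**Theorem B.** *Let $n\ge3$, and suppose that the total degrees and Pontryagin classes agree.*

1. *If $\rho\zeta|P^n$ is trivial, then $\alpha=\alpha'$ in $\pi^0(P^n;E')$ under the linear trivialization.*
2. *Otherwise, lift $\rho\zeta|P^n$ to the $(2n-1)$-connected cover $BO\langle 2n\rangle$. Let $R=MO\langle2n\rangle$, and let $\Theta:S^\zeta\to R$ be the resulting Thom class. Then $\Theta\alpha=\alpha'$ in $R^0(P^n;E')$.*

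**Proof of Theorem A from Theorem B.** Let $\xi'=\sum L^{d_i'}-(n+k+1)L$. Equip $P\times BO\langle n+1\rangle$ with the sum of $\xi'$ and the universal bundle. A normal $(n-1)$-smoothing is an $n$-connected normal map to this space. We use Kreck's theorem [Kr, Proposition 10] in the form [CN, Proposition 1.9]:

> Suppose $n\ge3$ and $\mathbf d'\ne(1),(2),(2,2)$. If a closed $2n$-manifold and $X_n(\mathbf d')$ have equal Euler characteristics and admit bordant normal $(n-1)$-smoothings, then they are orientation-preservingly diffeomorphic.

The three excluded multidegrees are determined by $d$ and $p_1$, so we may ignore them.

Represent $X$ by equations $w_i^{d_i}=f_i(z_0,\dots,z_n)$ with the $f_i$ generic. It then lies in the total space of $kL\to P^n$, as the transverse inverse image of a section under the power map $kL\to\bigoplus L^{d_i}$. Its Pontryagin–Thom class is therefore the Atiyah dual of $\alpha|P^n$. The same holds for $X'$ and $\alpha'$.

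Theorem B now says that $X$ and $X'$ are normally bordant over $P^n$ in case (1), and over $P^n\times BO\langle2n\rangle$ in case (2). Map onward to $P\times BO\langle n+1\rangle$. The resulting maps from $X$ and $X'$ are $n$-connected by the Lefschetz theorem.

Bordant manifolds have Euler characteristics of the same parity, so $g$ is an integer. Surgery on $g$ trivial $(n-1)$-spheres in $X$ gives a bordant normal $(n-1)$-smoothing of $X\# g(S^n\times S^n)$. Kreck's theorem applies to this manifold. ∎

## 3. Conventions at a prime

Fix a prime $p$, and write $\operatorname{ord}$ for the $p$-adic valuation. From now on spectra and the spaces $BU$, $BSO$, $BSG$, $G/O$ are $p$-completed. Ordinary homology and cohomology have coefficients in $\mathbb F_p$.

Now $I=x\mathbb Z_p[[x]]=[P,BU]$, and (1) holds over $\mathbb Z_p$. Let $q$ be an integer that topologically generates $\mathbb Z_p^\times$ if $p$ is odd, and let $q=3$ if $p=2$. Put

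$$D=\psi^q-1,\qquad \mathcal J=DI+(\psi^{-1}-1)I,\qquad \varepsilon=\begin{cases}1&p\text{ odd},\\0&p=2.\end{cases}$$

By compactness and continuity, $\mathcal J$ contains $(\psi^c-1)I$ for every unit $c$, and $\mathcal J=DI$ for odd $p$. Let $\varphi:P\to P$ classify $L^p$. We also write $\varphi$ for the induced operation $\psi^p$ on $I$. It preserves $\mathcal J$.

An *oriented system* is a local system of $p$-complete spheres classified by a map to $BSG$. Equivalences between oriented systems are required to have fibre degree one.

**The Adams conjecture** [Qu]. The map $D:BSO\to BSO$ lifts to a map $\eta_q:BSO\to G/O$. Thus $BU\xrightarrow{D}BU\to BSG$ is null. The same holds for $\psi^{-1}-1$, whose realification is zero. In particular $S^\omega$ is trivial for $\omega\in\mathcal J$.

**Lemma 3.1.** *Any two equivalences between two given oriented systems on $P$ are homotopic.*

*Proof.* We must show that the reduced $p$-complete stable cohomotopy group $\tilde\pi^0(P)$ vanishes. Since $BC_{p^\infty}\to P$ is a mod $p$ equivalence, this group is $\lim_j\tilde\pi^0(BC_{p^j})$. By the Segal conjecture for cyclic groups [Ra1], the $j$th term is the $p$-completed Burnside ring of $C_{p^j}$ modulo the span of the trivial orbit. Each nontrivial orbit restricts to $p$ times an orbit of $C_{p^{j-1}}$. So the limit is zero. ∎

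Let $\mathbb S=F_0\leftarrow F_1\leftarrow\cdots$ be the minimal mod $p$ Adams tower, and put $Q_c=\mathbb S/F_c$. We have $\pi_0F_c=p^c\mathbb Z_p$. A congruence *mod $F_c$* means equality after reducing coefficients to $Q_c$, or to the truncation of $Q_c$ in use.

The comparison theorem for Adams resolutions gives a map of towers $F_1\otimes F_c\to F_{c+1}$ that is the identity for $c=0$. Passing to quotients and iterating gives maps of towers

$$\kappa:F_1^{\otimes\nu}\otimes Q_c\longrightarrow Q_{\nu+c},$$

compatible with $F_1^{\otimes\nu}\to\mathbb S$.

**The vanishing line** ([Ad], [Li]; see [Ra2, Theorem 3.4.5]). The Adams $E_2$-term of $\mathbb S$ vanishes in filtration $f$ and stem $i>0$ in the following ranges.

* For odd $p$: $i<2(p-1)f-2$.
* For $p=2$: $i<2f-e$, where $e=1,1,2,3$ for $f\equiv0,1,2,3\pmod4$.

**Lemma 3.2.** *Let $m=(p-1)t$, and let $E$ be an oriented system. Suppose that $c\ge t+1$, or that $p=2$, $4\mid t$ and $c=t$.*

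1. *A class in $\pi^0(P^{m-1};E)$ that has fibre degree zero and vanishes mod $F_c$ is zero.*
2. *The map $\pi^{-1}(P^{m-1};E)\to Q_c^{-1}(P^{m-1};E)$ is onto.*

*Proof.* By minimality, the Adams $E_2$-term of $F_c$ is the part of that of $\mathbb S$ in filtrations $\ge c$. Hence $\pi_{2i}F_c=0$ for $0<i<m$. Induction over the cells shows that fibre degree is injective on $F_c^0(P^{m-1};E)$. Both statements follow from the long exact sequence of $F_c\to\mathbb S\to Q_c$. ∎

## 4. The effect of $\varphi$ on $K$-theory

For $f=\sum a_ix^i\in\mathbb Q_p[[x]]$, define

$$v(f)=\inf_i\Bigl(\operatorname{ord}a_i+\frac{i}{p-1}\Bigr).$$

Put $z=\log(1+x)$, so that $Dz^i=(q^i-1)z^i$. Thus $D$ is invertible on $x\mathbb Q_p[[x]]$.

Let $\varpi^{p-1}=p$. Since $\operatorname{ord}(i!)\le(i-1)/(p-1)$, both $x/\varpi$ and $z/\varpi$ are coordinates on the same power series ring over $\mathbb Z_p[\varpi]$. So $v$ has the same formula in the coordinate $z$. Moreover, $x\frac d{dx}$ and $z\frac d{dz}$ differ by a unit of that ring.

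For $p=2$, similarly, $y/4$ and $z^2/4$ are coordinates on the same power series ring over $\mathbb Z_2$. Hence $v(\sum b_iy^i)=\inf(\operatorname{ord}b_i+2i)$, and $y\frac d{dy}$ differs from $\frac12z\frac d{dz}$ by a unit. In this case we also have $v(\rho f)\ge v(f)+1$ and $v(Df)\ge v(f)+1$.

Define the *level* of $\zeta\in I$ by

$$\lambda(\zeta)=\sup\{t\in\mathbb N:\ \zeta\in I^{(p-1)t}+\mathcal J\}.$$

The operator $D$ is invertible on $I^i/I^{i+1}$ unless $p-1$ divides $i$. Therefore $\zeta\in I^m+\mathcal J$ implies $(p-1)\lambda(\zeta)\ge m$. In particular $\lambda(\zeta)\ge1$.

**Lemma 4.1.** *If $\lambda(\zeta)=t<\infty$, then $\lambda(\varphi\zeta)=pt$.*

*Proof.* We may assume $\zeta\in I^m$, where $m=(p-1)t$.

*Odd $p$.* For any $f\in I$, the number $(p-1)\lambda(f)$ is the index of the first nonintegral $x$-coefficient of $D^{-1}f$. So $D^{-1}\zeta=\sum_{i\ge m}b_ix^i$ with $b_m\notin\mathbb Z_p$.

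Since $\operatorname{ord}(q^i-1)\le1+\operatorname{ord}i$, the operator $z\frac d{dz}D^{-1}$ lowers $v$ by at most one. Hence

$$\operatorname{ord}(ib_i)\ge-1-\frac{i-m}{p-1}.$$

Write $\varphi x=x^p+pxg$ with $g\in\mathbb Z[x]$. Then

$$D^{-1}\varphi\zeta=\sum_{i\ge m}\sum_{c=0}^i b_i\binom ic p^c x^{pi-(p-1)c}g^c.$$

A term can contribute in degree $\le pm$ only if $(i-m)/(p-1)\le c/p$. If also $c\ge1$, the identity $\binom ic=\frac ic\binom{i-1}{c-1}$ and the bound $\operatorname{ord}c\le c/p$ give

$$\operatorname{ord}\Bigl(b_i\binom icp^c\Bigr)\ge c-\operatorname{ord}c-1-\frac cp>-1.$$

These terms are therefore integral. The only remaining term in degree $\le pm$ is $b_mx^{pm}$. So the first nonintegral coefficient has index $pm$.

*The case $p=2$.* For $f\in I$, suppose that $b_j$ is the first nonintegral coefficient of $D^{-1}\rho f=\sum b_iy^i$. Modulo $D(y\mathbb Z_2[[y]])$, the series $\rho f$ begins with $(9^j-1)b_jy^j$. Since $\operatorname{ord}(9^j-1)=3+\operatorname{ord}j$, formula (1) gives

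$$\lambda(f)=\begin{cases}2j-1&\text{if }\operatorname{ord}(jb_j)=-3,\\ 2j&\text{if }\operatorname{ord}(jb_j)>-3.\end{cases}\tag{2}$$

Take $f=\zeta$. Then $j=\lceil t/2\rceil$, we have $b_i=0$ for $i<j$, and $v(\rho\zeta)\ge t+1$. Differentiating as before gives

$$\operatorname{ord}(ib_i)\ge v(\rho\zeta)-3-2i.$$

Since $\varphi y=y^2+4y$, the coefficient of $y^l$ in $D^{-1}\rho\varphi\zeta$ is

$$b_l'=\sum_{2i-c=l}\binom ic4^cb_i.$$

A term with $c\ge1$ has valuation at least

$$c-\operatorname{ord}c+v(\rho\zeta)-3-l.\tag{3}$$

Terms with $c=0$ occur only for $l\ge t$. Thus $b_l'$ is integral for $l<t$, and the terms of $b'_t$ with $c\ge3$ are integral.

If $t$ is odd, the only remaining term of $b_t'$ is $4jb_j$. It has valuation $-1$ by (2).

If $t$ is even, the remaining terms are $b_j$ and the term with $c=2$, which has valuation at least $-1$. If $\operatorname{ord}b_j=-1$, then $\rho\zeta\in(4y^j,y^{j+1})$. In that event $v(\rho\zeta)\ge t+2$, and the term with $c=2$ is integral by (3). So for even $t$ we always have $\operatorname{ord}b'_t=\operatorname{ord}b_j$.

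For either parity, $b'_t$ is nonintegral and $\operatorname{ord}(tb_t')>-3$. Now (2) gives $\lambda(\varphi\zeta)=2t$. ∎

**Lemma 4.2.** *Suppose that $\zeta\in I^{(p-1)t}$ has level $t$, and put $b=\lceil\log_pt\rceil$. Then*

$$\varphi\zeta=\zeta_1+D\mu+(\psi^{-1}-1)\mu',$$

*where $\zeta_1\in I^{(p-1)pt}$, and $\mu,\mu'\in I$ satisfy $v(\mu),v(\mu')\ge pt-b-2+\varepsilon$.*

*Proof.* Since $v(\varphi x)=p/(p-1)$, we have $v(\varphi\zeta)\ge pt$. Put $e=b+2-\varepsilon$. Then $\operatorname{ord}(q^i-1)\le e$ for $0<i<(p-1)pt$.

For odd $p$, let $\mu$ be the part of $D^{-1}\varphi\zeta$ of $x$-degree less than $(p-1)pt$, and let $\mu'=0$. The series $\mu$ is integral by Lemma 4.1. Computing in the coordinate $z$ gives $v(\mu)\ge pt-e$.

For $p=2$, let $\beta$ be the part of $D^{-1}\rho\varphi\zeta$ of $y$-degree less than $t$. It is integral, and $v(\beta)\ge2t+1-e$. Put $\mu=x\beta/y$. Then $\rho\mu=\beta$ and $v(\mu)\ge2t-e$.

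Because $\lambda(\varphi\zeta)=2t$, the series $\rho(\varphi\zeta-D\mu)$ lies in $(2y^t,y^{t+1})$. By (1),

$$\varphi\zeta-D\mu=\zeta_1+(\bar x-x)g$$

for some $\zeta_1\in I^{2t}$ and $g\in\mathbb Z_2[[y]]$. The last summand has $v\ge2t-e+1$. On $\mathbb Z_2[[x]]$ the function $v$ is the $(2,x)$-adic valuation, and $v(\bar x-x)=2$. So $\mu'=xg$ has the required properties. ∎

## 5. Approximate Thom classes

Let $ku=K_0\leftarrow K_1\leftarrow\cdots$ be the minimal Adams tower of connective $K$-theory, and let $B_s=\Omega_0^\infty K_s$. Thus $B_0=BU$. The map $\pi_*K_s\to\pi_*ku$ is injective with image $(p,v_1)^s$, where $v_1$ is the $(p-1)$st power of the Bott class.

Every $\zeta\in I$ with $v(\zeta)\ge s$ lifts to $B_s$. To see this, write $\zeta=\sum_{i=0}^sp^{s-i}\zeta_i$ with $\zeta_i$ divisible by $x^{(p-1)i}$, and hence by $v_1^i$ in $ku^*(P)$. Multiplication by $p$ and by $v_1$ each has positive Adams filtration, so the lift exists. It is unique up to homotopy because $ku/K_s$ has homotopy only in even degrees.

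**Lemma 5.1.** *The map $B_{s+1}\to B_s$ is zero on reduced homology in degrees less than $2p^s$.*

*Proof.* We use two facts about Brown–Gitler spectra.

First, let $T(2k)$ be the dual Brown–Gitler spectrum whose cohomology is the Brown–Gitler module $J(2k)$, and put $T(2k+1)=\Sigma T(2k)$. For $i\ge2$ there is a surjection

$$[T(i),Z]\longrightarrow\mathbf D_iH_*(\Omega_0^\infty Z),$$

natural in the spectrum $Z$ ([GLM], [Go, §11]). Here $\mathbf D$ is the Dieudonné functor on connected bicommutative Hopf algebras. It is exact, and $\mathbf D_i$ contains the primitives of degree $i$.

The spaces $B_s$ are simply connected. A nonzero element of lowest positive degree in the image of $H_*B_{s+1}\to H_*B_s$ is primitive. It therefore suffices to prove that

$$[T(i),K_{s+1}]\to[T(i),K_s]\quad\text{is zero for }2\le i<2p^s.\tag{4}$$

Second, we use Miller's description of the modules $J(2k)$ [Sc, §2.4]. As a module over the first two Milnor primitives $\partial_0,\partial_1$,

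$$\bigoplus_kJ(2k)=\Lambda(\sigma_0,\sigma_1,\dots)\otimes\mathbb F_p[\xi_0,\xi_1,\dots].$$

Here $\sigma_i,\xi_i\in J(2p^i)$ have degrees $1$ and $2$, and the index $2k$ is additive on monomials. The $\xi_i$ are cycles. Up to sign,

$$\partial_0\sigma_i=\xi_i,\qquad\partial_1\sigma_{i+1}=\xi_i^p,\qquad\partial_1\sigma_0=0.$$

Let $k\ge1$, and write $\Sigma(k)$ for its base $p$ digit sum. The module $J(2k)$ is $\partial_0$-acyclic. Its $\partial_1$-homology has two generators: a monomial $e_0$ in the $\xi_i$, of degree $2\Sigma(k)$, and a class $e_1$ of degree $2\Sigma(k-1)+1$.

Let $\ell$ be the Adams summand of $ku$. The Adams $E_2$-term for maps from $T(2k)$ to $\ell$ is the cohomology of

$$C=\bigl(J(2k)[v_0,v_1],\ v_0\partial_0+v_1\partial_1\bigr).$$

The element $e\,v_0^iv_1^j$ has filtration $i+j$ and stem $2(p-1)j-|e|$. By $\partial_0$-acyclicity, $C/v_1$ has no cohomology in positive filtration. So in positive filtration $H(C)$ injects into $H(C[v_1^{-1}])$.

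The $v_0$-Bockstein spectral sequence for $C[v_1^{-1}]$ starts from $\mathbb F_p[v_0,v_1^{\pm1}]\{e_0,e_1\}$ and is finite in each bidegree. The complex becomes acyclic when $v_0$ is inverted, and $e_0$ is a cycle. So $e_1$ supports a differential. Since

$$\Sigma(k-1)+1=\Sigma(k)+(p-1)\operatorname{ord}k,$$

its target must be a nonzero scalar times $v_0^{1+\operatorname{ord}k}v_1^{-\operatorname{ord}k}e_0$.

The surviving classes are $e_0v_0^iv_1^j$ with $0\le i\le\operatorname{ord}k$. They all have even stem. Those of stem $\le0$ satisfy $(p-1)(i+j)\le\Sigma(k-1)+1$. For $k<p^s$ this forces $i+j\le s$.

Finally, $ku=\bigvee_{j=0}^{p-2}\Sigma^{2j}\ell$. So for $2\le i<2p^s$, the $E_2$-term for $[T(i),ku]$ vanishes in filtrations greater than $s$. By dimension shifting, the $E_2$-term for $[T(i),K_s]$ vanishes in positive filtration. This proves (4). ∎

Let $M_s$ be the Thom spectrum of $B_s\to BU\to BSG$, with bottom cell $\mathbb S\to M_s$. For a parameter $a\ge1$, put

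$$\bar Q_c=\tau_{\le 2p^a-2}Q_c,\qquad c(s)=\max(1,s-a+1).$$

The fibre $W_c$ of $\bar Q_{c+1}\to\bar Q_c$ is a sum of mod $p$ Eilenberg–Mac Lane spectra in degrees between $0$ and $2p^a-2$. Indeed, it is obtained from $F_c/F_{c+1}$ by truncating and taking a quotient of the top homotopy group. The maps $\kappa$ descend to the $\bar Q_c$, since $F_1$ is connective.

**Lemma 5.2.** *There is a map of towers of spectra under $\mathbb S$,*

$$\theta_s^a:M_s\longrightarrow\bar Q_{c(s)}\qquad(s\ge0).$$

*Proof.* For $s\le a$ use the mod $p$ Thom class. Given $\theta^a_s$ with $s\ge a$, the obstruction to lifting it one stage under $\mathbb S$ lies in $[M_s/\mathbb S,\Sigma W_{c(s)}]$. By the Thom isomorphism, it consists of reduced cohomology classes of $B_s$ of degrees less than $2p^a$. These vanish on $B_{s+1}$ by Lemma 5.1. ∎

Fix such a map of towers for each $a$. If $v(\zeta)\ge s$, the lift of $\zeta$ to $B_s$ gives a Thom class $\theta_s^a(\zeta):S^\zeta\to\bar Q_{c(s)}$ over $P$. These classes are compatible as $s$ varies.

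**Lemma 5.3.** *Suppose that $\zeta,\mu,\mu'\in I$ all have $v\ge s$.*

1. *Let $\chi=\zeta+D\mu+(\psi^{-1}-1)\mu'$. Under the unique equivalence $S^\chi\simeq S^\zeta$, we have $\theta_s^a(\chi)\equiv\theta^a_s(\zeta)$ mod $F_{\max(1,s-a)}$.*
2. *In the truncation belonging to $a$, we have $\theta_s^{a+1}(\zeta)\equiv\theta_s^a(\zeta)$ mod $F_{\max(1,s-a-1)}$.*

*Proof.* Lift $D$ and $\psi^{-1}-1$ to self-maps of the Adams tower of $ku$. The expressions $\zeta$ and $\chi$ then define two maps of towers from $Y_s=B_s\times B_s\times B_s$ to $B_s$. By the Adams conjecture, the two induced oriented systems on $Y_0$ are equivalent. Fix an equivalence. Pulling back $\theta^a$ gives two compatible families of Thom classes for one system on the tower $Y_s$.

We claim that they agree mod $F_{\max(1,s-a)}$ on $Y_s$. For $s\le a+1$ this is the uniqueness of the mod $p$ Thom class.

Suppose it holds for some $s\ge a+1$. The difference in $\bar Q_{s-a+1}$ then comes from $W_{s-a}$, so it is given by cohomology classes of $Y_s$ in degrees at most $2p^a-2$. The degree zero component vanishes, because both Thom classes are the unit on a fibre and $\pi_0W_{s-a}\to\pi_0\bar Q_{s-a+1}$ is injective. The other components vanish on $Y_{s+1}$, by Lemma 5.1 and the Künneth theorem. This proves the claim.

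Pulling back to $P$ and using Lemma 3.1 gives (1). The same induction on the tower $B_s$ gives (2), using $a+1$ in place of $a$ and keeping the smaller truncation. ∎

## 6. The induction

### 6.1. Difference classes

A *comparison* $\mathcal C$ of *weight* $\nu$ consists of oriented systems $E,E'$ on $P$ and sections $\alpha,\alpha'$ of equal fibre degree, together with lifts $\tilde\alpha,\tilde\alpha'$ to $F_1^{\otimes\nu}\otimes E$ and $F_1^{\otimes\nu}\otimes E'$.

Call $\zeta\in I$ *admissible* if $E\simeq S^\zeta\otimes E'$. The equivalence is unique by Lemma 3.1. Admissibility depends only on $\zeta$ modulo $\mathcal J$.

The class $u_p$ vanishes in $H^0(P)$, so it lifts to $F_1\otimes S^{L^p-L}$. Fix such a lift. Multiplying both sections on the left by $u_p^w$ gives a comparison $u_p^w\mathcal C$ of weight $\nu+w$, with the same admissible classes.

For admissible $\zeta$ with $v(\zeta)\ge s$, define

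$$\delta^a(\zeta)=\kappa\bigl(\theta^a_s(\zeta)\,\tilde\alpha\bigr)-\alpha'\ \in\ \bar Q^0_{\nu+c(s)}(P;E').\tag{5}$$

These classes are compatible as $s$ varies, so we omit $s$ from the notation. They have the following properties.

* **(D1)** $\delta^a(\zeta)\equiv0$ mod $F_\nu$. Both terms factor through $\kappa$, and $Q_0=0$.
* **(D2)** If $\delta^a(\zeta)\equiv0$ mod $F_c$ for $\mathcal C$, then it vanishes mod $F_{c+w}$ for $u_p^w\mathcal C$. Indeed, the new class is the $\kappa$-product of the lift of $u_p^w$ with the old class.
* **(D3)** In the situation of Lemma 5.3(1), $\delta^a(\chi)\equiv\delta^a(\zeta)$ mod $F_{\nu+s-a}$.
* **(D4)** In the situation of Lemma 5.3(2), $\delta^{a+1}(\zeta)\equiv\delta^a(\zeta)$ mod $F_{\nu+s-a-1}$.

We also need a relative version. Let $A\to P$ have homotopy cofibre $P/A$, and suppose that the lift of $\zeta$ is factored through a pointed map $f:P/A\to B_s$. This identifies $E$ with $E'$ over $A$. Since $\theta^a_s$ is a map under $\mathbb S$, it also identifies the first term of (5) with $\alpha$ over $A$. A homotopy $\gamma:\alpha|A\simeq\alpha'|A$ therefore refines (5) to a class

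$$\Delta(f,\gamma)\in\bar Q^0_{\nu+c(s)}(P,A;E').$$

This class is natural for maps of pairs. Since $\theta^a$ is a map of towers under $\mathbb S$, replacing $f$ by a pointed lift to $B_{s+1}$ does not change $\Delta$ mod $F_{\nu+c(s)}$. Changing $\gamma$ by an element of $\pi^{-1}(A;E')$ changes $\Delta$ by the coboundary of that element.

### 6.2. The inductive step

Let $t\ge1$ and $b=\lceil\log_pt\rceil$. Call a triple $(\mathcal C,\zeta,t)$ *good* if the following three conditions hold.

1. The class $\zeta$ is admissible, lies in $I^{(p-1)t}$ and has level $t$. If $p=2$, then $4\mid t$.
2. The weight satisfies $\nu\ge2b+2$.
3. The restriction of $\delta^{b+2}(\zeta)$ to $P^{pt-1}$ vanishes mod $F_{t+\varepsilon}$.

Condition 3 makes sense because $v(\zeta)\ge t$ and $\nu+c(t)\ge t+1$.

**Proposition 6.1.** *Let $(\mathcal C,\zeta,t)$ be good.*

1. *We have $\alpha=\alpha'$ on $P^{(p-1)t-1}$ under the linear trivialization of $\zeta$.*
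2. *For every $w\ge2$, there is $\zeta_1\in\varphi\zeta+\mathcal J$ such that $(u_p^w\varphi^*\mathcal C,\zeta_1,pt)$ is good.*

*Proof.* Put $m=(p-1)t$ and $a=b+2$. The truncation degree satisfies $2p^a-2\ge2p^2t-2$. So truncation does not affect degree $0$ cohomology of $P^{p^2t-1}$ or its skeleta, nor degree $-1$ cohomology of $P^{m-1}$.

On $P^{m-1}$, the class $\delta^a(\zeta)$ is the image of $\alpha-\alpha'$. Lemma 3.2(1) gives the first assertion. We prove the second in four steps.

**Step 1: choosing a relative class.** Write $S(V)\to P$ for the sphere bundle of $V$. Then $S(jL)\to P$ is equivalent to $P^{j-1}\subset P$.

Since $\zeta\in I^m$, it comes from a class in $ku^0(P,P^{m-1})$ divisible by $v_1^t$. This gives a pointed map $f:P/S(mL)\to B_t$. By the first assertion, there is a homotopy $\gamma:\alpha\simeq\alpha'$ on $S(mL)$.

Restrict $\Delta=\Delta(f,\gamma)$ to $(P^{pt-1},P^{m-1})$ and reduce mod $F_{t+\varepsilon}$. By goodness, the result is a coboundary. By Lemma 3.2(2), we can change $\gamma$ to make it zero. Since $pt=m+t$, the exact sequence of the triple now shows that

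$$\Delta\bmod F_t\ \text{ comes from the pair }\bigl(P,S((m+t)L)\bigr).\tag{6}$$

**Step 2: pulling back.** We use the following observation repeatedly.

> $(*)$ If a map of pairs over $P$ is zero on mod $p$ cohomology, it takes a twisted $\bar Q_{c+1}$-class that vanishes mod $F_c$ to zero.

Indeed, such a class comes from $W_c$, and twisting $W_c$ by an oriented system gives a constant system.

Pull everything back along $\varphi$. By (6), $\varphi^*\Delta$ mod $F_t$ comes from $(P,S((m+t)L^p))$. For each $j$, the map

$$(P,S(jL^p))\longrightarrow(P,S((j+1)L^p))$$

multiplies Thom classes by $c_1(L^p)=p\,c_1(L)$. So it is zero on mod $p$ cohomology. Applying $(*)$ a total of $t$ times gives

$$\varphi^*\Delta\equiv0\pmod{F_t}\quad\text{on }(P,S(mL^p)).\tag{7}$$

**Step 3: gaining $m$ filtrations.** For $0\le i\le m$, let

$$V_i=iL\oplus(m-i)L^p.$$

Taking the $p$th power in one summand gives a map $(P,S(V_{i+1}))\to(P,S(V_i))$ over $P$. It multiplies Thom classes by $p$, so it is zero on mod $p$ cohomology.

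Start with $f_0=\varphi^*f$. Given a pointed map $f_i:P/S(V_i)\to B_{t+i}$, its pullback to $P/S(V_{i+1})$ lifts to a pointed map

$$f_{i+1}:P/S(V_{i+1})\to B_{t+i+1},$$

because the obstruction consists of mod $p$ cohomology classes pulled back from $P/S(V_i)$.

Let $\gamma_i$ be the pullback of $\gamma$ to $S(V_i)$, and put $\Delta_i=\Delta(f_i,\gamma_i)$. Since $\nu\ge a$, the class $\Delta_i$ is defined mod $F_{t+i+1}$. To that precision, $\Delta_{i+1}$ is the pullback of $\Delta_i$. By (7) and $(*)$, induction gives $\Delta_i\equiv0$ mod $F_{t+i}$.

Take $i=m$ and pass to the absolute class. For the comparison $\varphi^*\mathcal C$ we obtain

$$\delta^a(\varphi\zeta)\equiv0\pmod{F_{pt}}\quad\text{on }P.$$

**Step 4: restoring the hypotheses.** Now work with $u_p^w\varphi^*\mathcal C$. Its weight is $\nu_1=\nu+w\ge2b+4$. By (D2), $\delta^a(\varphi\zeta)$ vanishes mod $F_{pt+2}$.

Take $\zeta_1,\mu,\mu'$ from Lemma 4.2. Apply (D3) with $s=pt-b-2+\varepsilon$, which is nonnegative. Since

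$$\nu_1+s-a\ge(2b+4)+(pt-b-2+\varepsilon)-(b+2)=pt+\varepsilon,$$

we get $\delta^a(\zeta_1)\equiv0$ mod $F_{pt+\varepsilon}$.

Next apply (D4) with $s=pt$. Since $\nu_1+pt-a-1\ge pt+1$, the same congruence holds for $\delta^{a+1}(\zeta_1)$ in the truncation belonging to $a$. That truncation has no effect on $P^{p^2t-1}$. So condition 3 holds for the new triple.

Condition 1 holds by Lemma 4.1. Condition 2 holds because $\lceil\log_p(pt)\rceil=b+1$. ∎

### 6.3. Starting the induction

Return to the systems $E,E'$ and classes $\alpha,\alpha',\zeta$ associated with two multidegrees in Section 2.

**Proposition 6.2.** *Suppose that $d=d'$ and $\zeta\in I^{n+1}+\mathcal J$. Then there is $\zeta^*\in I^{n+1}\cap(\zeta+\mathcal J)$ such that $\alpha=\alpha'$ on $P^n$, under the equivalence $E\simeq S^{\zeta^*}\otimes E'$ and the linear trivialization of $\zeta^*$. If $p\nmid d$, one can take $\zeta^*=0$.*

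*Proof.* For $i\ge0$, let $w_i$ be the number of entries of $\mathbf d$ divisible by $p^{i+1}$, and define $w_i'$ similarly. These sequences are nonincreasing and have the same sum $\operatorname{ord}d$.

For $c$ prime to $p$, the class $c^{-1}u_c$ trivializes $S^{L^c-L}$. Factoring the power maps therefore identifies $(E,\alpha)$ with

$$\bigotimes_{i\ge0}(\varphi^i)^*\bigl(S^{L^p-L},u_p\bigr)^{\otimes w_i},\tag{8}$$

after dividing $\alpha$ by the unit $d/p^{\operatorname{ord}d}$. The same holds for $(E',\alpha')$, with the same unit. Also

$$\zeta\equiv\sum_i(w_i-w'_i)\,\varphi^i(L^p-L)\pmod{\mathcal J}.$$

If $w_i=w'_i$ for all $i$, take $\zeta^*=0$.

Otherwise, let $l$ be the least index with $w_l\ne w'_l$. The tails of the two sequences starting at $l$ have equal sums, so both $w_l$ and $w'_l$ are positive. Let $\mathcal C_0$ be the comparison obtained from these tails by (8). It has the admissible class

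$$\zeta_0=\sum_{i\ge0}(w_{l+i}-w'_{l+i})\,\varphi^i(L^p-L).$$

For $1\le j\le l$, put $\mathcal C_j=u_p^{w_{l-j}}\varphi^*\mathcal C_{j-1}$. Then $\mathcal C_l$ is our original comparison up to the common unit, and $\zeta\equiv\varphi^l\zeta_0$ mod $\mathcal J$.

Consider the functional

$$f\longmapsto\frac1p\sum_{u^p=1}f\big|_{L=u}.$$

It vanishes on $\mathcal J$, takes $I^{(p-1)r}$ into $p^{r-1}\mathbb Z_p$, and takes $\zeta_0$ to $w_l-w_l'\neq0$. Hence $r=\lambda(\zeta_0)$ is finite, and

$$\max(w_l,w'_l)\ge1+p^{r-1}.$$

It follows that $w_i\ge1+p^{r-1}\ge2$ for $i<l$, and that the weight $\nu_j$ of $\mathcal C_j$ satisfies

$$\nu_j\ge(j+1)(1+p^{r-1}).\tag{9}$$

By Lemma 4.1, $\varphi^j\zeta_0$ has level $t_j=rp^j$. In particular, the hypothesis on $\zeta$ gives $(p-1)t_l\ge n+1$.

*Odd $p$.* By (9), $\nu_0\ge2r$. This is at least $r+1$ and at least $2\lceil\log_pr\rceil+2$. Choose a representative of $\zeta_0+\mathcal J$ in $I^{(p-1)r}$. By (D1), it forms a good triple with $\mathcal C_0$ and $t_0$. Apply Proposition 6.1(2) $l$ times, and then Proposition 6.1(1).

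*The case $p=2$.* By (9), $\nu_j\ge t_j+1$ for $j\le\min(l,2)$. If $l\le1$, choose any $\zeta^*\in I^{t_l}\cap(\zeta+\mathcal J)$ and apply Lemma 3.2(1) directly.

If $l\ge2$, then $t_2=4r$ and

$$\nu_2\ge3r+3\ge2r+4\ge2\lceil\log_2t_2\rceil+2.$$

By (D1), any representative of $\varphi^2\zeta_0+\mathcal J$ in $I^{t_2}$ forms a good triple with $\mathcal C_2$ and $t_2$. Conclude by Proposition 6.1 as before. ∎

## 7. Proof of Theorem B

The groups in Theorem B are finitely generated, so it suffices to prove the equalities after completing at each prime.

### The exceptional case at $p=2$

Evaluate $\rho\zeta$ at $L=-1$, that is, at $y=-4$. The result is $4(w_0-w'_0)$, and it has valuation exactly $n+1$. Thus $d$ is even, both $w_0$ and $w'_0$ are positive, and

$$\operatorname{ord}d\ge2^{n-1}+1\ge n+2.$$

In case (1) of the theorem, put $R=\mathbb S$ and let $\Theta$ be the linear trivialization. In case (2), $R/\mathbb S$ is $(2n-1)$-connected with $\pi_{2n}=\mathbb Z/2$. So $Sq^1$ is nonzero on its bottom class, and its Adams $E_2$-term vanishes in positive filtration in stems $\le2n$.

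In either case, the vanishing line shows that the $E_2$-term of $R$ is zero in filtrations $\ge n+2$ and stems $1,\dots,2n$. Both $\Theta\alpha$ and $\alpha'$ lift to stage $n+2$ of the minimal Adams tower of $R$, and their fibre degrees agree. The proof of Lemma 3.2(1) gives $\Theta\alpha=\alpha'$.

### All remaining cases

If $p$ is odd, then $\zeta\equiv\frac12\rho\zeta$ mod $\mathcal J$, and $\frac12\rho\zeta\in I^{n+1}$. If $p=2$ and we are in the ordinary case, then $\zeta\in I^{n+1}+\ker\rho$. Either way,

$$\zeta\in I^{n+1}+\mathcal J,$$

and $\rho\zeta|P^n$ is trivial after completion.

It suffices to prove $\alpha=\alpha'$ under the linear trivialization of $\zeta$. This also covers case (2) at odd primes, since the lift to $BO\langle2n\rangle$ is then null.

Take $\zeta^*$ from Proposition 6.2, with $\zeta^*=0$ if $p\nmid d$, and put $\omega=\zeta-\zeta^*\in\mathcal J$. It remains to compare two trivializations of $S^\omega$ on $P^n$: the linear one, and the restriction of the unique trivialization on $P$. We must show that their discrepancy acts trivially on $\alpha$.

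Write $\rho\omega=D\beta$ with $\beta\in y\mathbb Z_p[[y]]=[P,BSO]$. By Lemma 3.1, the trivialization on $P$ is the one given by $\eta_q\beta:P\to G/O$. So the two trivializations agree whenever $\beta|P^n=0$.

The operator $D$ is triangular with nonzero diagonal entries, and $\rho\omega\in(y^{\lfloor n/2\rfloor+1})$. Hence $\beta\in(y^{\lfloor n/2\rfloor+1})$. As in Section 2, $\beta|P^n=0$ unless $p=2$, $n\equiv1\pmod4$, and the coefficient of $y^{(n+1)/2}$ in $\beta$ is odd. Assume from now on that $p=2$ and $n\equiv1\pmod4$. (In these dimensions, compare Baraglia's computation of the $\alpha$-invariant [Ba].)

*Suppose that $d$ is odd.* Then $\omega=\zeta$. Write $d_i=\pm3^{e_i}$ and $d_i'=\pm3^{e_i'}$ with exponents in $\mathbb Z_2$. Since $d=d'$, we have $\sum e_i=\sum e_i'$.

For a natural number $e$, the series $\beta_e=\sum_{0\le j<e}\psi^{3^j}y$ satisfies

$$D\beta_e=\psi^{3^e}y-y,\qquad \beta_e(-4)=-4e.$$

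By compactness, a series in $y\mathbb Z_2[[y]]$ with these two properties exists for every $e\in\mathbb Z_2$. Since $D$ is injective, $\beta=\sum_i(\beta_{e_i}-\beta_{e_i'})$. Thus $\beta(-4)=0$. This forces the coefficient of $y^{(n+1)/2}$ in $\beta$ to be divisible by $4$, so $\beta|P^n=0$.

*Suppose that $d$ is even.* The restriction $\beta|P^n$ is pulled back from some $\beta_0\in\pi_{2n}BSO=\mathbb Z/2$. The operator $D$ vanishes on this group. So $\eta_q\beta_0\in\pi_{2n}(G/O)$ comes from an element $e\in\pi_{2n}SG=\pi_{2n}\mathbb S$. Since $\pi_{2n}SO=0$, the map $\pi_{2n}SG\to\pi_{2n}(G/O)$ is injective, and hence $2e=0$.

The two trivializations therefore differ by the unit $1+e$, with $e$ supported on the top cell of $P^n$. On that cell $\alpha$ is the constant $d$. So multiplying by this unit changes $\alpha$ by the image of $d\cdot e$, which is zero.

This proves Theorem B, and with it Theorem A and the Sullivan conjecture. ∎
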